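\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\calclayout

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathbb J}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{construction*}{Construction}
\newtheorem*{notation*}{Notations}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Instantaneous unique continuation and the inverse rupture problem]{Instantaneous unique continuation for generic self-gravitating elastic bodies with application to the kinematic inverse rupture problem}
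\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast unique continuation propagates for elastic waves in generic smooth media. In a self-gravitating body, isotropic or anisotropic, a wave that vanishes on a small open set during an arbitrarily short time interval vanishes in the whole body during that interval. For general anisotropic elasticity without gravitation, unique continuation holds in the double cone of the fastest wave. Both statements fail for every real analytic medium. As an application, distant observations determine the slip and the friction force on a fault with no delay, even before the first seismic wave arrives.
\end{abstract}

\maketitle

\section{Introduction}

The unique continuation problem for a hyperbolic equation asks which part of a solution is determined by its restriction to a cylinder $(-T,T)\times U$.
For the scalar wave equation with time-independent coefficients, the solution is determined in the double cone $\{|t|+d(x,U)<T\}$, where $d$ is the travel time. This follows from the Holmgren--John theorem \cite{John} for analytic coefficients and from Tataru's theorem \cite{Tataru} for smooth ones, and it matches the finite speed of propagation. Quantitative versions were proved in \cite{BKL,LL,FO}.
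For the isotropic elasticity system, unique continuation across non-characteristic hypersurfaces is due to \cite{EINT,Bel}. For anisotropic systems with analytic or piecewise analytic coefficients, see \cite{ET,CNO}.
De Hoop, Lassas, Lu and Oksanen \cite{DLLO} made the result of \cite{EINT} quantitative and used it to recover the slip and the friction force on a fault.

A deformation of the cylinder through non-characteristic hypersurfaces has to stop at the first characteristic cone. For elastic waves these methods therefore propagate information at the \emph{slowest} shear speed, and the observation time in \cite{DLLO} exceeds the shear travel time. The gap between the slowest and the fastest cone is a recognized obstacle in control and inverse problems for systems, see \cite{BL,Yi}.
In the Earth this gap is unbounded, since an earthquake perturbs the gravity field instantly. Such signals have been recorded ahead of the first pressure wave \cite{Mon,Val} and have been used to track the magnitude of a rupture in progress \cite{Lic}. There is reason to doubt that they determine the wave. A Newtonian potential does not determine its mass distribution, and toroidal motions of a spherically symmetric non-rotating Earth do not perturb gravity at all.
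In this paper we show that the gap closes completely for generic smooth media.

\subsection{Main results}

Let $M\subset\R^3$ be a bounded connected open set with smooth boundary. A stiffness tensor is a real tensor with $C_{ijkl}=C_{jikl}=C_{klij}$ that is positive definite on symmetric matrices. Let $\cC$ be the set of smooth fields of stiffness tensors on $\overline M$, and $\cC_{\rm iso}$ the subset of isotropic fields
$$C_{ijkl}=\lambda\delta_{ij}\delta_{kl}+\mu(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).$$
In the $C^\infty$ topology, each of them is an open subset of a Fr\'echet space. A subset is \emph{residual} if it contains a countable intersection of dense open sets.

The displacement $u$ and the perturbation $\phi$ of the gravitational potential satisfy
\begin{equation}\label{eq-grav}
\rho\,\p_t^2u-\nabla\cdot(C:\nabla u)+Qu+\rho\nabla\phi=0,\qquad
\Delta\phi+4\pi G\,\nabla\cdot(\rho u)=0,
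\end{equation}
where $(C:\nabla u)_{ij}=\sum_{k,l}C_{ijkl}\p_lu_k$, $G>0$ is a constant, $\rho>0$ is the density, and $Q$ is a real first order matrix differential operator in $(t,x)$. Hydrostatic prestress, the background gravity field and rotation all enter through $Q$, see \cite[Chapter 3]{DT}.
We fix $\rho$ and $Q$ throughout, and assume that $\rho$ and the coefficients of $Q$ are time-independent and real analytic in $M$. For instance, $\rho=1$ and $Q=0$ are allowed. Smooth $\rho$ and $Q$ are covered by Remark \ref{rem-classes}.
Our main result is the following.

\begin{theorem}\label{thm-grav}
Let $\cX=\cC$ or $\cX=\cC_{\rm iso}$. There is a residual set of $C\in\cX$ with the following property.
Let $\Omega\subset M$ be open and connected, let $U\subset\Omega$ be open and nonempty, and let $T>0$.
If $(u,\phi)$ is a distribution solution of \eqref{eq-grav} in $(-T,T)\times\Omega$ and $u=0$ in $(-T,T)\times U$, then
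$$u=0\quad\text{and}\quad\nabla\phi=0\qquad\text{in }(-T,T)\times\Omega.$$
\end{theorem}

No boundary or initial condition is imposed, and $T$ may be arbitrarily small. Thus a generic self-gravitating body has the same unique continuation property as the heat equation, although gravitation enters the wave equation only through a lower order term.

Next we consider the system without self-gravitation,
\begin{equation}\label{eq-el}
\rho\,\p_t^2u-\nabla\cdot(C:\nabla u)+Qu=0.
\end{equation}
Let $\Gamma(x,\xi)_{ik}=\sum_{j,l}C_{ijkl}(x)\xi_j\xi_l$ be the Christoffel matrix, and set
$$c(x,\xi)=\max_{|a|=1}\big(\rho(x)^{-1}a\cdot\Gamma(x,\xi)a\big)^{1/2}.$$
This is a norm in $\xi$, and it gives the speed of the fastest wave. Measuring paths in $\Omega$ with the dual norm, we obtain the first arrival time $d_\Omega(x,y)$.

\begin{theorem}\label{thm-el}
There is a residual set of $C\in\cC$ with the following property. Let $\Omega,U,T$ be as in Theorem \ref{thm-grav}. If $u$ is a distribution solution of \eqref{eq-el} in $(-T,T)\times\Omega$ and $u=0$ in $(-T,T)\times U$, then $u=0$ in the double cone
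$$\big\{(t,x)\in(-T,T)\times\Omega:\ |t|+d_\Omega(x,U)<T\big\}.$$
\end{theorem}

The speed is optimal: by finite speed of propagation \cite{Rauch}, Cauchy data at $t=0$ supported in $\{d_\Omega(\cdot,U)>T\}$ are not seen in $(-T,T)\times U$. Nothing is assumed about the multiplicities of the wave speeds.
The theorems are not obtained by passing to the limit from analytic media, because the following holds.

\begin{proposition}\label{prop-analytic}
If $C\in\cC$ is real analytic in some nonempty open set, then it has neither the property in Theorem \ref{thm-grav} nor the one in Theorem \ref{thm-el}. In particular, the exceptional sets in both theorems are dense.
\end{proposition}

By duality we obtain controllability beyond the region filled by shear waves, cf.\ \cite{BL}.

\begin{corollary}\label{cor-control}
Assume in addition that $\rho>0$ and $Q$ are smooth on $\overline M$, and that $Q$ is formally symmetric and contains no time derivative. Let $u^F$ be the wave that starts from rest at $t=0$, vanishes on $\p M$, and is driven by a force $F\in C_0^\infty((0,T)\times U)$.
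For \eqref{eq-grav}, with $\phi=G|x|^{-1}*\nabla\cdot(1_M\rho u)$ and $C$ as in Theorem \ref{thm-grav}, the states $u^F(T)$ are dense in $L^2(M)$ for every $T>0$.
For \eqref{eq-el}, with $C$ as in Theorem \ref{thm-el}, they are dense in $L^2(\{d_M(\cdot,U)<T\})$.
\end{corollary}

The mechanism is easiest to see in a homogeneous isotropic medium with $Q=0$. Let $S$ be the trace-free part of the strain, and add $b(x)S$ to the stress. Then \eqref{eq-grav} gives
$$\Delta\big(\rho\phi-(\lambda+2\mu)\nabla\cdot u-(4\pi G)^{-1}\p_t^2\phi\big)=\nabla\cdot\nabla\cdot(bS).$$
A tiny bump $b$ thus acts as a quadrupole which broadcasts the local value of $S$ instantly. In a variable medium no such identity is available. We replace it by exact solutions with a complex phase, which read off $S$ at the bump for a short time beyond the region where the wave is already known. A hierarchy of bumps of very different sizes allows this step to be repeated. This is done in Section \ref{section-scatterers}, and the theorems are proved in Section \ref{section-generic}.

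Several ingredients have well-known sources. Small smooth perturbations that destroy all null solutions go back to Nirenberg \cite{Nir}, and category arguments for this purpose to Jacobowitz and Treves \cite{JT}. The convergent progressing waves of Lemma \ref{lemma-goursat} are of the type constructed by Ludwig \cite{Lud} and Hamada \cite{Ham}. Concentration by a Gaussian in a complex first integral is the device of Baouendi and Treves \cite{BT}. Testing a non-radiating inhomogeneity against exponentially growing solutions is familiar from \cite{BPS}, and unique continuation for the pressure part of a scattered shear wave is used, in a homogeneous background, in \cite{LMOSZ}.
Unlike those of \cite{DLLO}, our results are qualitative. We do not obtain an explicit modulus of stability.

\subsection{Kinematic inverse rupture problem}

Let $M$ represent the solid Earth and let $\Sigma\subset M$ be a fault. During an earthquake the equations of motion hold in $M\setminus\Sigma$, and the displacement jumps across $\Sigma$. The problem, as posed in \cite{DLLO}, is to find this jump and the friction force on $\Sigma$ from the displacement in a small set away from the fault.

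\smallskip
\noindent{\bf Informal Formulation of Result.}
{\it In a generic self-gravitating Earth, the displacement in any open set during any time interval determines the slip and the friction force on the whole fault during the same interval. In a generic anisotropic Earth without self-gravitation, the delay is the travel time of the fastest wave.}

\smallskip
The precise statement, which also allows an unknown fault, is Theorem \ref{thm-fault}.

\section{Unique continuation for perturbations of an analytic medium}\label{section-scatterers}

We treat \eqref{eq-grav} and \eqref{eq-el} together, calling them the gravitational and the elastic case. Both are written as $P_Cw=0$, where $w=(u,\phi)$ or $w=u$. We divide the second equation of \eqref{eq-grav} by $-4\pi G$. Then the formal transpose $P_C^t$ has the same form as $P_C$, with $Q$ replaced by its transpose. The principal symbol of both operators at the covector $(1,-\zeta)$ is the symmetric matrix
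$$A(x,\zeta)=\begin{pmatrix}\rho I-\Gamma(x,\zeta)&0\\0&-(4\pi G)^{-1}\zeta\cdot\zeta\end{pmatrix}\qquad\text{or}\qquad A(x,\zeta)=\rho I-\Gamma(x,\zeta).$$
Products of complex vectors and matrices are bilinear. For a $3\times3$ matrix $F$, set
$$\J F=\tfrac12(F+F^T)-\tfrac13(\operatorname{tr}F)I.$$
We regard $\J$ as an isotropic fourth order tensor. Replacing $C$ by $C+b\J$ changes the shear modulus and keeps the bulk modulus.

In the elastic case we use the generic irreducibility theorem of de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{DILV}: \emph{there is a nonzero polynomial $\mathcal R$ in the components of $C$ such that $\det(I-\Gamma(\zeta))$ is irreducible in $\C[\zeta_1,\zeta_2,\zeta_3]$ whenever $\mathcal R(C)\ne0$.}

\begin{notation*}
A slope $p\in\R^3$ is \emph{admissible} at $x$ if $p\neq0$ in the gravitational case, and if $c(x,p)>1$ and $\mathcal R(C(x))\ne0$ in the elastic case. This is an open condition on $(x,p,C)$.

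A \emph{lens} consists of an open ball $\omega$ with $\overline\omega\subset M$ and a real quadratic polynomial $f$ such that some $\p_jf$ has no zero on $\overline\omega$. It is admissible for $C$ if $\nabla f(x)$ is admissible at every $x\in\overline\omega$. We write
$$\psi(t,x)=t-f(x).$$
Given a lens and an integer $N\ge1$, let $\cS(C)$ be the set of $w$ such that
$$\|w\|_{W^{3,\infty}(\R^4)}\le N,\qquad \supp w\subset[-N,N]\times\overline\omega,\qquad P_Cw=0\ \text{ in }\{\psi<1/N\}.$$
By the Arzel\`a--Ascoli theorem, if $C_k\to C$ and $w_k\in\cS(C_k)$, then a subsequence of $w_k$ converges in $C^2$ to an element of $\cS(C)$. We refer to this fact as \emph{compactness}.
\end{notation*}

\subsection{Local results}

We first record the form of the Holmgren--John theorem that we need.

\begin{lemma}\label{lemma-holmgren}
Let $C$ be analytic in an open set $\Omega\subset M$, and assume $\Gamma(x,\xi)\ge\kappa^{-2}\rho(x)|\xi|^2I$ there. Let $P_Cw=0$ in $(t_1,t_2)\times\Omega$, and let $F=w$ or $F=\J\nabla u$. Suppose $x_0$ and $y$ are joined in $\Omega$ by a path of length $L$. If $F=0$ near $(t_1,t_2)\times\{x_0\}$, then $F=0$ near $(t_1+\kappa L,t_2-\kappa L)\times\{y\}$.
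\end{lemma}

\begin{proof}
Subdividing the path, we may assume $L=|y-x_0|<\operatorname{dist}(x_0,\p\Omega)$. Suppose $(t_0,y)\in\supp F$ with $t_1+\kappa L<t_0<t_2-\kappa L$, and set
$$g(t,x)=\kappa|x-x_0|+\big((t-t_0)^2+\epsilon^2\big)^{1/2}.$$
For small $\epsilon>0$, the set $\{g\le\kappa L+\epsilon\}$ is compact in $(t_1,t_2)\times\Omega$ and contains $(t_0,y)$. Hence $g$ attains its minimum over $\supp F$, at a point with $x\ne x_0$. At this point $dg$ is conormal to $\supp F$, so it lies in the analytic wave front set of $F$ \cite[Theorem 8.5.6]{H}, and hence in that of $w$. The latter contains only characteristic covectors, by the Sato--H\"ormander theorem (\cite[Theorem 8.6.1]{H}; see \cite{SKK} for square systems). But $|\p_tg|<1$ and $|\nabla g|=\kappa$, so $dg$ is non-characteristic.
\end{proof}

Fix $x$ and $p\in\R^3$. We call $\zeta=p+\sigma\xi$ an \emph{evanescent root} for $p$ if $\xi\in\R^3\setminus\{0\}$ and $\sigma$ is a simple non-real root of $\sigma\mapsto\det A(x,p+\sigma\xi)$. In the gravitational case we also require $\zeta\cdot\zeta=0$, and then $\rho I-\Gamma(x,\zeta)$ is invertible because the root is simple. The \emph{polarization} of $\zeta$ is
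$$a=(\rho I-\Gamma(x,\zeta))^{-1}\zeta\quad\text{(gravitational case)},\qquad 0\ne a\in\ker A(x,\zeta)\quad\text{(elastic case)}.$$
At an evanescent root,
$$0\ne\xi\cdot\nabla_\zeta\det A=\operatorname{tr}\big((\adj A)\,\xi\cdot\nabla_\zeta A\big).$$
So the kernel of $A$ is a line, $\adj A$ is a nonzero multiple of the tensor square of a kernel vector, and the bilinear form $\xi\cdot\nabla_\zeta A$ is nondegenerate on the kernel.

\begin{lemma}\label{lemma-span}
Let $p$ be admissible at $x$. As $\zeta$ runs over the evanescent roots for $p$, the matrices $\J(a\otimes\zeta)$ span the five-dimensional space of complex symmetric trace-free matrices.
\end{lemma}

\begin{proof}
\emph{Gravitational case.} Let $q\in\R^3$ with $q\perp p$ and $|q|=|p|$. For $s\in\R$ set
$$\zeta=\frac{p+iq}{1+is}=p+\frac{i}{1+is}\,\xi,\qquad \xi=q-sp.$$
Then $\zeta\cdot\zeta=0$ and $\xi\cdot\zeta=i|p|^2\neq0$. Since $\zeta\to0$ as $s\to\infty$, it is an evanescent root for large $s$, and
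$$\rho\,(1+is)^2\,\J(a\otimes\zeta)\longrightarrow(p+iq)\otimes(p+iq).$$
It suffices to show that these limits span. We may take $p=e_3$ and $q=(\cos\theta,\sin\theta,0)$. If $S$ is symmetric and $(p+iq)\cdot S(p+iq)=0$ for all $\theta$, then $S_{12}=S_{13}=S_{23}=0$ and $S_{11}=S_{22}=S_{33}$. If $S$ is also trace-free, then $S=0$.

\emph{Elastic case.} The polynomial $D=\det A(x,\cdot)$ is irreducible of degree $6$. By Lemma \ref{lemma-nonreal} and continuity of the roots, there is a nonempty open set of $\xi\in\R^3$ for which $D(p+\sigma\xi)$ has a non-real root $\sigma$. The polynomial
$$H_1(\zeta)=(\zeta-p)\cdot\nabla D(\zeta)-6D(\zeta)$$
has degree at most $5$ and vanishes at all multiple roots on lines through $p$. It is not zero, since otherwise $D(p+\sigma\xi)$ would be a multiple of $\sigma^6$ for all $\xi$.

Suppose that $S\ne0$ is symmetric and trace-free, and that $a\cdot S\zeta=0$ at all evanescent roots. Then the polynomial vector $(\adj A(x,\zeta))S\zeta$ vanishes at all evanescent roots. Its degree is at most $5$ and its linear part is $\rho^2S\zeta$, so it has a nonzero entry $H_2$. Thus every non-real root on a real line through $p$ lies in $\{D=H_1H_2=0\}$. This algebraic set has dimension at most one, because $D$ divides neither $H_1$ nor $H_2$. The vectors pointing from $p$ towards its points then lie in a proper algebraic subset of $\C^3$. Such a set contains no nonempty open subset of $\R^3$, which is a contradiction.
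\end{proof}

For the rest of this section we fix an integer $N$, a tensor field $C\in\cC$ that is analytic in $M$, and a lens $(\omega,f)$ that is admissible for $C$.

\begin{construction*}[Probes]
Let $x_*\in\overline\omega$, and let $\zeta=p+\sigma\xi$ be an evanescent root at $x_*$ for $p=\nabla f(x_*)$, with $|\xi|=1$. Choose orthonormal coordinates $x=(x_1,x')$ with $x_*=0$ and $\xi=e_1$. The root is simple, so the implicit function theorem and the Cauchy--Kovalevskaya theorem give a holomorphic function $\Phi$ near $0$ with
$$\det A(x,\nabla\Phi(x))=0,\qquad\nabla\Phi(0)=\zeta,\qquad\Phi(0,x')=f(0,x')-x'\cdot x'.$$
Put $\Theta=f-\Phi$. Then $\Theta(0,x')=|x'|^2$ for real $x'$, and $\p_1\Theta(0)=-\sigma\notin\R$.

Apply Lemma \ref{lemma-goursat} to $P_C^t$. It gives a holomorphic function $V(z,x)=O(z^2)$ such that $V(t-\Phi(x),x)$ is annihilated by $P_C^t$. In the elastic case we take $\p_z^2V(0,0)=a$ and write $V_u=V$. In the gravitational case we write $V=(V_u,V_\phi)$ and take $\p_z^2V(0,0)=(0,1)$. The terms of order $z^0$ and $z^1$ in the first three equations then give
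$$\p_z^2V_u=0,\qquad\big(\rho I-\Gamma(x,\nabla\Phi)\big)\p_z^3V_u=\rho\,(\p_z^2V_\phi)\nabla\Phi\qquad\text{on }\{z=0\}.$$
Thus, with $m=1$ in the elastic case and $m=2$ in the gravitational case,
\begin{equation}\label{def-E}
E(z,x):=\J\big(\nabla_xV_u-\p_zV_u\otimes\nabla\Phi\big)=z^mE_0(x)+O(z^{m+1}),
\end{equation}
where $E_0(x_*)$ is a nonzero multiple of $\J(a\otimes\zeta)$.

From now on $x$ is real. Choose $0<\theta<1/(2N)$ and a ball $B$ centered at $x_*$, with $\overline B\subset M$, such that $V$ is holomorphic near $\{|z|\le8\theta\}\times\overline B$ and
$$|\Theta|\le\theta/2,\qquad\p_1\Im\Theta\ne0\qquad\text{on }\overline B.$$
Let $\chi_1\in C_0^\infty(B)$ be equal to $1$ near $x_*$. If $x\in B$ and $\Theta(x)$ is real, then $x_1=0$ and $\Theta(x)=|x'|^2$. Hence $\Theta$ takes no value in $(-\infty,0]$ on $\supp\nabla\chi_1$, and there is $0<h<\theta/8$ such that
\begin{equation}\label{half-strip}
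x\in\supp\nabla\chi_1\quad\Longrightarrow\quad\Re\Theta(x)>4h\ \text{ or }\ |\Im\Theta(x)|>4h.
\end{equation}
Finally, let $B'\subset B$ be a ball centered at $x_*$ on which $\chi_1=1$ and $|\Theta|<h$. We call this collection of data a \emph{probe}.
\end{construction*}

Fix a real function $\beta\in C_0^\infty(\R^3)$ with $\int\beta=1$. The bumps $e^{-\sqrt k}\beta(k(x-x_0))$ tend to zero in $C^\infty$ as $k\to\infty$. The next lemma shows that they nevertheless leave a constraint on limits of solutions. It requires only that a thin slab through $x_0$ is free of other perturbations.

\begin{lemma}\label{lemma-probe}
Fix a probe, a point $x_0\in B'$ and a number $s\le0$. Let $b_k\in C_0^\infty(\omega)$, and assume that for some $\gamma>0$ and all large $k$,
\begin{equation}\label{slab}
b_k(x)=e^{-\sqrt k}\beta(k(x-x_0))\quad\text{ if }x\in B\text{ and }|\Im(\Theta(x)-\Theta(x_0))|<2\gamma.
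\end{equation}
Suppose that $w_k\in\cS(C+b_k\J)$ vanish in $\{\psi\le s\}$ and converge in $C^2$ to $w$. Set $S(\tau)=\J\nabla u(f(x_0)+s+\tau,x_0)$, where $u$ is the displacement component of $w$. Then
\begin{equation}\label{volterra}
\int_0^rE(\tau-r,x_0):S(\tau)\,d\tau=0\qquad\text{for }0\le r\le h.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\gamma\le h$. Fix $r\in[0,h]$ and put
$$\tau=\psi-s,\qquad z=\tau-r+\Theta(x)-\Theta(x_0).$$
Then $z$ differs from $t-\Phi(x)$ by a constant, and $|z|<3\theta$ on $\{0\le\tau\le2\theta,\ x\in\overline B\}$. Define
$$g_k(z)=\exp\big(-k(1-e^{-\pi z/\gamma})^2\big),\qquad v_k=\int_\gamma^zV(z-z',x)\,g_k(z')\,dz'.$$
Since $V=\p_zV=0$ on $\{z=0\}$, derivatives of order at most two pass under the integral sign. The coefficients are time-independent, so $P_C^tv_k=0$ exactly. Moreover, the displacement component of $v_k$ satisfies
\begin{equation}\label{strain-v}
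\J\nabla v_{k,u}=\int_\gamma^zE(z-z',x)\,g_k(z')\,dz'.
\end{equation}

Consider the set
$$Y=\{\Re z\ge\gamma\}\cup\big\{\big||\Im z|-\gamma\big|\le\gamma/8\big\}.$$
On its first part $|e^{-\pi z/\gamma}|\le e^{-\pi}$. On its second part $1-e^{-\pi z/\gamma}$ has modulus at least $1$ and argument in $[-\pi/8,\pi/8]$. Hence $|g_k|\le e^{-k/2}$ on $Y$. If $z\in Y$ and $|z|<3\theta$, then the path from $\gamma$ to $z$ that runs first vertically and then horizontally stays in $Y\cap\{|z'|<4\theta\}$. Therefore
\begin{equation}\label{v-small}
v_k=O(e^{-k/2})\qquad\text{where }z\in Y.
\end{equation}

Let $\chi=\chi_0(\tau)\chi_1(x)\chi_2(\Im z)$, where $\chi_0,\chi_2$ are smooth, $\chi_0=1$ on $(-\infty,\theta]$, $\chi_0=0$ on $[2\theta,\infty)$, $\chi_2(y)=1$ for $|y|\le7\gamma/8$, and $\chi_2(y)=0$ for $|y|\ge9\gamma/8$. We claim that
\begin{equation}\label{cutoff}
z\in Y\qquad\text{on }\supp(d\chi)\cap\{\tau\ge0\}.
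\end{equation}
This is clear on $\supp\chi_2'$. On $\supp\chi_0'$ we have $\Re z\ge\theta-h-\theta/2-h>\gamma$. On $\supp\nabla\chi_1\cap\supp\chi$ we have $|\Im\Theta(x)|\le h+9\gamma/8<4h$, so \eqref{half-strip} gives $\Re z>-h+4h-h>\gamma$. This proves \eqref{cutoff}.

The function $\chi w_k$ has compact support in $\{0\le\tau\le2\theta,\ x\in B\}$. On this set $\psi<1/N$, so the equation for $w_k$ holds. Hence
$$0=\int v_k\cdot P_C(\chi w_k)=\int v_k\cdot[P_C,\chi]w_k-\int b_k\,\nabla(\chi v_{k,u}):\J\nabla u_k.$$
By \eqref{v-small} and \eqref{cutoff}, all terms containing a derivative of $\chi$ are $O(e^{-k/2})$. We use \eqref{slab}, note that $\chi_1\chi_2=1$ on the bump for large $k$, and multiply by $k^{7/2}e^{\sqrt k}$. This gives
\begin{equation}\label{limit}
\int\!\!\int_0^{2\theta}k^3\beta(k(x-x_0))\,\chi_0(\tau)\,\big(k^{1/2}\J\nabla v_{k,u}\big):\J\nabla u_k\,d\tau\,dx\longrightarrow0.
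\end{equation}

On the bump, $x=x_0+O(1/k)$ and $z=\tau-r+O(1/k)$. The real part of $(1-e^{-\pi z'/\gamma})^2$ is nonnegative on $\R$ and locally Lipschitz. So $g_k$ is bounded, uniformly in $k$, at distance $O(1/k)$ from $[-4\theta,4\theta]$. Thus \eqref{strain-v} gives, on the bump,
$$k^{1/2}\J\nabla v_{k,u}=\int_\gamma^{\tau-r}E(\tau-r-z',x_0)\,k^{1/2}g_k(z')\,dz'+O(k^{-1/2}).$$
By Laplace's method, the positive measures $k^{1/2}g_k\,dz'$ on $[-4\theta,4\theta]$ converge to $\gamma\pi^{-1/2}\delta_0$. The last integral therefore converges boundedly to $-\gamma\pi^{-1/2}E(\tau-r,x_0)$ for $\tau<r$, and to $0$ for $\tau>r$. Now \eqref{volterra} follows from \eqref{limit}.
\end{proof}

\subsection{Global results}

Lemma \ref{lemma-probe} gives information at isolated points. The next lemma spreads such information from a fine net, at a cost proportional to the mesh size.

\begin{lemma}\label{lemma-spread}
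There is a constant $K$, depending only on $C,\rho$ and the lens, such that the following holds. Let $\cO\subset\omega$ be a finite union of disjoint closed balls of radii less than $\epsilon$. Let $\cO'\subset\omega\setminus\cO$ be open, with $\operatorname{dist}(x,\cO')<\epsilon$ for all $x\in\overline\omega$. Let $b$ be supported in $\cO$, with $C+b\J\in\cC$, and let $s_1\le1/N$. If $w\in\cS(C+b\J)$ and $\J\nabla u=0$ in $\{\psi<s_1,\ x\in\cO'\}$, then $w=0$ in $\{\psi<s_1-K\epsilon\}$.
\end{lemma}

\begin{proof}
Let $\Lambda=\max_{\overline\omega}|\nabla f|$, and let $\kappa$ be as in Lemma \ref{lemma-holmgren} for a neighborhood of $\overline\omega$. A segment in $\overline\omega$ with endpoints outside $\cO$ can be diverted around slightly enlarged balls along great circles. The resulting path lies in $\overline\omega\setminus\cO$, is at most $\pi/2$ times as long, and stays within $2\epsilon$ of the segment.

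Let $x\in\overline\omega\setminus\cO$. It is joined to $\cO'$ by such a path of length less than $2\epsilon$. Near this path the coefficients are analytic and $f>f(x)-3\Lambda\epsilon$. By Lemma \ref{lemma-holmgren}, $\J\nabla u=0$ near $(t,x)$ whenever
$$\psi(t,x)<s_2:=s_1-(3\Lambda+2\kappa)\epsilon.$$

Next, let $x\in\omega\setminus\cO$ and $\psi(t,x)<s_3:=s_2-2\Lambda\epsilon$. Join $x$ to $\p\omega$ by a segment parallel to a coordinate axis along which $f$ increases, and divert it as above. Then $\psi(t,\cdot)<s_2$ on the path. So for $t'$ near $t$, the field $u(t',\cdot)$ is a conformal Killing field in a connected neighborhood of the path. In three dimensions such a field is a polynomial. It vanishes outside $\overline\omega$, hence it vanishes near the whole path. In the gravitational case \eqref{eq-grav} then gives $\nabla\phi=0$ there, and $\phi=0$ because $\phi$ vanishes outside $\overline\omega$. Thus $w=0$ in $\{\psi<s_3,\ x\notin\cO\}$.

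Finally, let $W$ be one of the balls and let $t<s_3+\min_Wf$. Then $w=0$ on $\p W$. In the gravitational case, the Poisson equation therefore bounds $\|\nabla\phi\|_{L^2(W)}$ by a constant times $\|u\|_{L^2(W)}$. By Korn's inequality, the energy
$$\mathcal E(t)=\int_W\rho|\p_tu|^2+\big((C+b\J):\nabla u\big):\nabla u\,dx$$
satisfies $\mathcal E'\le c_0\mathcal E$ for some constant $c_0$. It vanishes for $t<-N$, so $w=0$ in $W$ for all these times. The lemma follows with $K=7\Lambda+2\kappa$.
\end{proof}

\begin{construction*}[Positions of the bumps]
By Lemma \ref{lemma-span}, each $x_*\in\overline\omega$ is the center of five probes whose matrices $E_0(x_*)$ form a basis. They form a basis also on a ball around $x_*$ contained in the five balls $B'$. Call this ball a \emph{patch}. Cover $\overline\omega$ by finitely many patches. From now on we use only their probes, and $h$ denotes the smallest of the numbers $h$ of these probes.

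Put $s_j=-jh/2$. Choose $J$ so large that $\{\psi\le s_J\}$ does not meet $[-N,N]\times\overline\omega$, and choose $\epsilon>0$ with $K\epsilon<h/2$.

Call a set $Z$ \emph{separated} if, for every probe, $\Im\Theta$ is injective on $Z\cap\overline B$. The level sets of $\Im\Theta$ in $\overline B$ are closed and nowhere dense. So a finite separated set remains separated after adding a suitable new point from any given nonempty open set. Hence there are disjoint finite sets $Z_1,\dots,Z_J\subset\omega$ with separated union, such that $\operatorname{dist}(x,Z_j)<\epsilon$ for all $x\in\overline\omega$ and all $j$.

Around each point of the union take a closed ball $W\subset\omega$ of radius less than $\epsilon$. Take the radii so small that the balls are disjoint, that each lies in a patch, and that
\begin{equation}\label{shadows}
\text{for every probe, the sets }\Im\Theta(W\cap\overline B)\text{ are pairwise disjoint.}
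\end{equation}
Let $\cO_j$ be the union of the balls centered in $Z_j$.
\end{construction*}

We now insert the bumps, in the order opposite to the one in which they are used. The bumps that serve the last step of the continuation are chosen first, and each earlier step is served by much smaller ones.

\begin{proposition}\label{prop-main}
Every neighborhood of $0$ in $C^\infty(\overline M)$ contains a function $b\in C_0^\infty(\omega)$ such that
$$\sup_{\{\psi\le0\}}|w|<1\qquad\text{for all }w\in\cS(C+b\J).$$
\end{proposition}

\begin{proof}
Let $\mathcal N$ be an open neighborhood of $0$, so small that $C+b\J\in\cC$ for $b\in\mathcal N$. We show by induction on $j=0,\dots,J$ that there is $b\in\mathcal N$, supported in $\cO_1\cup\dots\cup\cO_j$, with the property
\begin{equation}\label{Hj}
w\in\cS(C+b\J),\quad w=0\text{ in }\{\psi\le s_j\}\quad\Longrightarrow\quad\sup_{\{\psi\le0\}}|w|<1.
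\end{equation}
For $j=0$ take $b=0$. For $j=J$ the vanishing condition is automatic, and we get the proposition.

Suppose that $b$ has this property for some $j<J$, and that no function has it for $j+1$. Write $s=s_{j+1}$. Let $X$ be a finite separated subset of the interior of $\cO_{j+1}$, and put
$$b_k=b+e^{-\sqrt k}\sum_{x_0\in X}\beta(k(x-x_0)).$$
Then $b_k\to b$ in $C^\infty$. For large $k$, the function $b_k$ lies in $\mathcal N$ and is supported in $\cO_1\cup\dots\cup\cO_{j+1}$. By assumption there are $w_k\in\cS(C+b_k\J)$ with
\begin{equation}\label{bad}
w_k=0\text{ in }\{\psi\le s\},\qquad\sup_{\{\psi\le0\}}|w_k|\ge1.
\end{equation}
By compactness, a subsequence converges in $C^2$ to some $w_X\in\cS(C+b\J)$, which also satisfies \eqref{bad}.

Let $x_0\in X$, and consider any of the five probes of a patch containing $x_0$. By \eqref{shadows} and the separation of $X$, the number $\Im\Theta(x_0)$ does not belong to the compact set
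$$\Im\Theta\big(\overline B\cap(\supp b\cup(X\setminus\{x_0\}))\big).$$
So \eqref{slab} holds for small $\gamma$ and large $k$, and Lemma \ref{lemma-probe} gives \eqref{volterra} for $w_X$. Differentiate \eqref{volterra} $m+1$ times in $r$. By \eqref{def-E},
$$m!\,E_0(x_0):S(r)=\int_0^r\p_z^{m+1}E(\tau-r,x_0):S(\tau)\,d\tau,\qquad0\le r\le h.$$
The five matrices $E_0(x_0)$ form a basis, so $|S(r)|\le c_0\int_0^r|S(\tau)|\,d\tau$ for some constant $c_0$. By Gronwall's inequality, $S=0$ on $[0,h]$. Thus $\J\nabla u_X=0$ on $\{\psi\le s+h,\ x\in X\}$.

Now let $X$ run through an increasing sequence of finite separated sets whose union is dense in $\cO_{j+1}$. By compactness again, we obtain $w\in\cS(C+b\J)$ such that
$$\J\nabla u=0\ \text{ on }\{\psi\le s+h,\ x\in\cO_{j+1}\},\qquad\sup_{\{\psi\le0\}}|w|\ge1.$$
Apply Lemma \ref{lemma-spread} with $\cO=\cO_1\cup\dots\cup\cO_j$ and with $\cO'$ the interior of $\cO_{j+1}$. Since $s+h-K\epsilon>s+h/2=s_j$, it gives $w=0$ in $\{\psi\le s_j\}$. This contradicts \eqref{Hj}.
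\end{proof}

\section{Unique continuation for generic media}\label{section-generic}

Let $\cX$ be $\cC$ or $\cC_{\rm iso}$ in the gravitational case, and let $\cX=\cC$ in the elastic case. Polynomial tensor fields are dense in $\cX$. Call a lens \emph{rational} if the center and the radius of $\omega$ and the coefficients of $f$ are rational.

\begin{lemma}\label{lemma-lens}
There is a residual set of $C\in\cX$ with the following property. Let $(\omega,f)$ be a rational lens that is admissible for $C$, and let $\delta>0$. If $w\in C_0^\infty(\R\times\omega)$ and $P_Cw=0$ in $\{\psi<\delta\}$, then $w=0$ in $\{\psi\le0\}$.
\end{lemma}

\begin{proof}
Fix a rational lens and an integer $N$. The tensors for which the lens is admissible form an open subset of $\cX$. Let $\mathcal F$ consist of those among them for which some $w\in\cS(C)$ satisfies $\sup_{\{\psi\le0\}}|w|\ge1$. By compactness, $\mathcal F$ is closed in this open subset. By Proposition \ref{prop-main}, no polynomial tensor field is an interior point of $\mathcal F$. So $\mathcal F$ is nowhere dense. Remove these countably many sets from $\cX$. If $w$ violated the conclusion for a remaining $C$, a multiple of $w$ would show that $C\in\mathcal F$ for large $N$.
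\end{proof}

For a solution $w$ in $(-T,T)\times\Omega$, define
\begin{equation}\label{def-front}
\ell(x)=\sup\big\{s\in[0,T]:\ \big((-s,s)\times\{x\}\big)\cap\supp w=\emptyset\big\},\qquad x\in\Omega.
\end{equation}

\begin{lemma}\label{lemma-lipschitz}
There is a residual set of $C\in\cX$ such that, for all $\Omega$ and $T$ and every smooth solution $w$, the function $\ell$ is locally Lipschitz.
\end{lemma}

\begin{proof}
Fix a ball $B=B(x_0,R)$ with rational center and radius and with $\overline B\subset M$, and fix positive integers $\kappa,N$. Consider the open set of $C$ such that $\Gamma(x,\xi)>\kappa^{-2}\rho(x)I$ for $x\in\overline B$ and $|\xi|=1$. Let $\mathcal F'$ consist of those $C$ in this set for which there is a solution $w$ in $(-\kappa R,\kappa R)\times B$ with
$$\|w\|_{W^{3,\infty}}\le N,\qquad w=0\ \text{ for }|x-x_0|<1/N,\qquad\sup_{|t|+\kappa|x-x_0|<\kappa R}|w|\ge1.$$
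The set $\mathcal F'$ is relatively closed by the Arzel\`a--Ascoli theorem, and it contains no polynomial tensor field by Lemma \ref{lemma-holmgren}. So it is nowhere dense.

Let $C$ lie outside all these sets. Then a smooth solution near a time translate of the closed cylinder, which vanishes near its axis, vanishes in the inscribed double cone. Let $x,y$ lie in a sufficiently small ball in $\Omega$, and let $\kappa$ be suitable for a neighborhood of this ball. If $|t|<\ell(x)-\kappa|x-y|$, choose $x_0$ close to $x$ and $R$ slightly larger than $|x-y|$. The cylinder centered at $(t,x_0)$ shows that $w=0$ near $(t,y)$. Hence $\ell(y)\ge\ell(x)-\kappa|x-y|$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-grav} and \ref{thm-el}]
Let $C$ satisfy Lemmas \ref{lemma-lens} and \ref{lemma-lipschitz}, both for the given system and for the system with reversed time. In the elastic case we also require that $\mathcal R(C(x))\ne0$ for almost every $x$. This condition is residual as well. Indeed, the set of $C$ for which $\{x:\mathcal R(C(x))=0\}$ has measure less than $1/N$ is open, and it contains the dense set of polynomial fields with $\mathcal R(C(\cdot))\not\equiv0$.

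It suffices to treat smooth solutions. To see this, convolve $w$ in time, which shortens the time interval by an arbitrarily small amount. Then all time derivatives of $w$ lie locally in one Sobolev space $H^s$. Let $L$ be the part of $P_C$ without time derivatives. The operator $L-\p_t^2$ is elliptic in $(t,x)$, and $(L-\p_t^2)w$ is a linear combination of $\p_tw$ and $\p_t^2w$. So all time derivatives of $w$ lie locally in $H^{s+2}$, and by iteration $w$ is smooth.

In the gravitational case we may take $U$ to be a ball. By \eqref{eq-grav}, $\phi$ is then a function of $t$ alone in $(-T,T)\times U$, and we subtract this function from $\phi$. Thus in both cases $w=0$ in $(-T,T)\times U$. The function $\ell$ in \eqref{def-front} is locally Lipschitz and equals $T$ on $U$.

We claim that $p=\nabla\ell(x_0)$ is not admissible at any point $x_0$ where $\ell$ is differentiable. Suppose that it is. Then $p\ne0$, so $0<\ell(x_0)<T$. Put $\omega=B(x_0,R)$ and
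$$f(x)=\ell(x_0)+p\cdot(x-x_0)+\epsilon R\big(1-2|x-x_0|^2/R^2\big),$$
so that $|\nabla f-p|\le4\epsilon$ on $\omega$. Choose first $\epsilon$ and then $R$ small. Then $(\omega,f)$ is an admissible lens, $x_0\in\omega$, $\overline\omega\subset\Omega$, and
$$f(x_0)>\ell(x_0),\qquad f<\ell\ \text{ on }\p\omega,\qquad 0<f<T\ \text{ and }\ \ell>0\ \text{ on }\overline\omega.$$
These conditions are open, so we can make the lens rational. Choose $\delta>0$ such that $f+2\delta<\ell$ on $\p\omega$ and $f+2\delta<T$ on $\overline\omega$. Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,\delta]$ and $\chi=0$ on $[2\delta,\infty)$. Define $\tilde w=\chi(\psi)w$ in $(0,T)\times\omega$ and $\tilde w=0$ elsewhere. Since $\supp w$ does not meet $\{|t|<\ell(x)\}$, we have $\tilde w\in C_0^\infty(\R\times\omega)$ and $P_C\tilde w=0$ in $\{\psi<\delta\}$. By Lemma \ref{lemma-lens}, $w=0$ near $(\ell(x_0),x_0)$. Reversing time, $w=0$ near $(-\ell(x_0),x_0)$ as well. This contradicts the definition of $\ell(x_0)$ and proves the claim.

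We conclude by Rademacher's theorem. In the gravitational case $\nabla\ell=0$ almost everywhere, so $\ell\equiv T$ in $\Omega$. In the elastic case $c(x,\nabla\ell(x))\le1$ almost everywhere. Mollifying $\ell$ and integrating along paths gives $|\ell(x)-\ell(y)|\le d_\Omega(x,y)$, so $\ell\ge T-d_\Omega(\cdot,U)$.
\end{proof}

\begin{remark}\label{rem-classes}
The proof of Theorem \ref{thm-grav} uses only that the class of media is a Baire space, that analytic media are dense in it, and that it is stable under small perturbations $C\mapsto C+b\J$. So for any fixed $C_0\in\cC$ that is analytic in $M$, the theorem holds for $C_0+b\J$ with generic $b$: a generic shear modulus is enough. In the same way, both theorems hold for a residual set of smooth triples $(\rho,Q,C)$ on $\overline M$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop-analytic}]
The matrix $\Gamma(x,\xi)$ cannot be a multiple of the identity for all $\xi$. Otherwise there is $\alpha>0$ with $C_{iiii}=C_{ijij}=\alpha$ and $C_{iijj}=-\alpha$ for $i\ne j$, and then $\sum_{i,j}C_{iijj}=-3\alpha$ contradicts positivity.

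Hence there is a point $(x_*,\xi_*)$, with $C$ analytic near $x_*$, where the smallest eigenvalue $\lambda_-(x,\xi)$ of $\Gamma$ is less than the largest one. Choose such a point where the multiplicity of $\lambda_-$ is minimal. Then the multiplicity is locally constant and $\lambda_-$ is analytic. Scale $\xi_*$ so that $\lambda_-(x_*,\xi_*)=\rho(x_*)$; then $c(x_*,\xi_*)>1$. By Euler's identity $\xi_*\cdot\nabla_\xi\lambda_-=2\rho\ne0$, so there is a real analytic solution of
$$\lambda_-(x,\nabla\Phi)=\rho,\qquad\Phi(x_*)=0,\qquad\nabla\Phi(x_*)=\xi_*.$$
The kernel of $A(x,\nabla\Phi)$ has constant dimension. On the kernel at $x_*$, the form $\xi_*\cdot\nabla_\zeta A$ equals $-2\rho$ times the scalar product. Apply Lemma \ref{lemma-goursat} to $P_C$ and a real nonzero kernel vector. Then
$$w=1_{\{t>\Phi(x)\}}\Re V(t-\Phi(x),x)$$
is a $C^1$ distribution solution near $(0,x_*)$, and $(0,x_*)\in\supp u$.

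Let $\Omega$ be a small ball around $x_*$. Since $c(x_*,\nabla\Phi(x_*))>1$, there are points $y$ arbitrarily close to $x_*$ with $d_\Omega(x_*,y)<\Phi(y)$. Choose $T$ strictly between these two numbers, and a ball $U\ni y$ on which $\Phi>T$. Then $u=0$ in $(-T,T)\times U$, while $(0,x_*)$ belongs to the double cone.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-control}]
After eliminating $\phi$, the equation reads $\p_t^2u+\mathcal Lu=\rho^{-1}F$, where $\mathcal L$ is self-adjoint and bounded below in $L^2(M,\rho\,dx)$. Suppose $g$ is orthogonal to all $u^F(T)$. By Duhamel's formula, the free wave
$$v(t)=\mathcal L^{-1/2}\sin\big((T-t)\mathcal L^{1/2}\big)g$$
vanishes in $(0,T)\times U$. It is odd about $t=T$, so it vanishes in $(0,2T)\times U$. Since $g=-\p_tv(T)$, Theorem \ref{thm-grav} gives $g=0$ in $M$, and Theorem \ref{thm-el} gives $g=0$ in $\{d_M(\cdot,U)<T\}$. In the latter case all $u^F(T)$ are supported in this set, by finite speed of propagation.
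\end{proof}

\section{Application to fault dynamics}\label{section-fault}

A \emph{fault} is a compact smooth orientable surface $\Sigma\subset M$ with boundary, with unit normal $n$. A \emph{rupture} on $\Sigma$ is a solution of \eqref{eq-grav} or \eqref{eq-el} in $(-T,T)\times(M\setminus\Sigma)$ whose displacement is of class $H^2$ up to each side of $\Sigma$, locally near the interior points of $\Sigma$. Let $u_\pm$ and $(\nabla u)_\pm$ be the traces from the two sides. The slip is $u_+-u_-$. The traction on each side, and with it the normal stress and the friction force, is the sum of a known prestress term and a linear expression in $u_\pm$ and $(\nabla u)_\pm$, see \cite[Section 4.2]{DLLO}. No friction law is assumed.

The \emph{slipping set} consists of the points of $(-T,T)\times M$ having no neighborhood in which $u$ is of class $H^1$. Over the interior of $\Sigma$, it is the support of the slip.

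\begin{theorem}\label{thm-fault}
Let $u^{(1)},u^{(2)}$ be the displacements of two ruptures on faults $\Sigma_1,\Sigma_2$. Assume that $\Omega=M\setminus(\Sigma_1\cup\Sigma_2)$ is connected, and that $u^{(1)}=u^{(2)}$ in $(-T,T)\times U$ for some nonempty open set $U\subset\Omega$.
\begin{enumerate}
\item In the gravitational case, let $C$ be as in Theorem \ref{thm-grav}. Then $u^{(1)}=u^{(2)}$ almost everywhere in $(-T,T)\times M$, and the slipping sets coincide. If $\Sigma_1=\Sigma_2=\Sigma$, then the slips, the normal stresses and the friction forces coincide on $(-T,T)\times\Sigma$.
\item In the elastic case, let $C$ be as in Theorem \ref{thm-el} and let $\Sigma_1=\Sigma_2=\Sigma$. Put $d_\pm(x)=\lim_{\epsilon\to0^+}d_\Omega(x\pm\epsilon n,U)$ for interior points $x$ of $\Sigma$. Then the displacements and the tractions on the side $\pm$ coincide on $\{|t|+d_\pm(x)<T\}$.
\end{enumerate}
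\end{theorem}

\begin{proof}
The difference of the two ruptures solves the system in $(-T,T)\times\Omega$. In case (1), its displacement vanishes there by Theorem \ref{thm-grav}. The faults have measure zero, and all the quantities in question are determined by the displacement almost everywhere.

In case (2), let $|t|+d_\pm(x)<T$. Any two points of a small one-sided neighborhood of $x$ are joined by a short path in $\Omega$. So a one-sided neighborhood of $(t,x)$ lies in the double cone of Theorem \ref{thm-el}. The difference vanishes in this neighborhood, and hence so do its traces.
\end{proof}

\begin{remark}
The interior observation can be replaced by one on the surface. Let the body be a smooth domain $M_0$ with $\overline{M_0}\subset M$, and let $S_0\subset\p M_0$ be open. An $H^2$ solution with zero Cauchy data on $(-T,T)\times S_0$ extends by zero across $S_0$, and the theorems apply to the extension. At a traction-free surface, these Cauchy data are determined by the displacement on $S_0$ and the exterior potential near $S_0$.
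\end{remark}

\appendix
\section{}

For a holomorphic function $\Phi(x)$ and an operator $P$ with analytic time-independent coefficients, let $\tilde P$ be obtained from $P$ by replacing $\p_t$ with $\p_z$ and $\nabla$ with $\nabla-\nabla\Phi\,\p_z$. If $\tilde PV=0$, then $P$ annihilates $V(t-\Phi(x)-z_0,x)$ for every constant $z_0$, wherever this function is defined.

\begin{lemma}\label{lemma-goursat}
Let $C$ be analytic and $\Phi$ holomorphic near $x_*$, and let $P=P_C$ or $P=P_C^t$. Assume that $\ker A(x,\nabla\Phi(x))$ has constant dimension near $x_*$. Assume also that, for some real vector $\xi$, the bilinear form $\xi\cdot\nabla_\zeta A(x_*,\nabla\Phi(x_*))$ is nondegenerate on the kernel at $x_*$. Then for every $a_0$ in this kernel there is a holomorphic function $V(z,x)$ near $(0,x_*)$ with
$$\tilde PV=0,\qquad V=\p_zV=0\ \text{ on }\{z=0\},\qquad\p_z^2V(0,x_*)=a_0.$$
\end{lemma}

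\begin{proof}
Take $x_*=0$ and $\xi=e_1$. We write $\mathcal D_k$ for any differential operator in $x$ of order at most $k$ whose coefficients are holomorphic and independent of $z$. With $A$ evaluated at $(x,\nabla\Phi(x))$,
$$\tilde P=A\,\p_z^2-\sum_{j=1}^3(\p_{\zeta_j}A)\,\p_j\p_z+\mathcal D_0\p_z+\mathcal D_2.$$
Choose a holomorphic invertible matrix $R(x)$ whose first columns are a basis of $\ker A$. Since $A$ is symmetric, $R^TAR=\operatorname{diag}(0,A')$ with $A'$ invertible. The upper left block of $R^T(\p_{\zeta_1}A)R$ is invertible by assumption. Writing $V=R(V',V'')$, the equation becomes
\begin{equation}\label{goursat}
\begin{aligned}
\p_z\p_1V'&=\mathcal D_0\p_z\p_2V'+\mathcal D_0\p_z\p_3V'+\mathcal D_0\p_zV'+\mathcal D_1\p_zV''+\mathcal D_2(V',V''),\\
\p_z^2V''&=\mathcal D_1\p_z(V',V'')+\mathcal D_2(V',V'').
\end{aligned}
\end{equation}
Let $a_0=R(0)(a',0)$, and let $\p^{-1}$ denote integration from $0$. We look for a solution
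$$V'=\tfrac12z^2a'+\p_z^{-1}\p_1^{-1}F',\qquad V''=\p_z^{-2}F'',$$
with $F=(F',F'')$ vanishing on $\{z=0\}$. Then $V$ has the required values on $\{z=0\}$. The system \eqref{goursat} takes the form $F=\mathcal KF+F_0$, where $F_0$ is holomorphic. Each term on the right of \eqref{goursat} contains at most one $z$-derivative, so $F_0$ and $\mathcal KF$ vanish on $\{z=0\}$.

On power series in $y=(z,x_1,x_2,x_3)$ consider the complete norm
$$\|F\|=\sum_\alpha\frac{|\p^\alpha F(0)|}{|\alpha|!}\,r^\alpha,\qquad r=(\epsilon^3,\epsilon^2,\epsilon,\epsilon).$$
A series of finite norm converges near $0$, because $|\alpha|!\le4^{|\alpha|}\alpha!$. The quotient $\alpha!/|\alpha|!$ does not increase when an entry of $\alpha$ increases. So multiplication by $\sum g_\alpha y^\alpha$ has norm at most $\sum|g_\alpha|r^\alpha$, which stays bounded as $\epsilon\to0$ for each coefficient in \eqref{goursat}. Shifting the index of summation gives
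$$\|\p^\nu\p^{-\mu}F\|\le r^{\mu-\nu}\|F\|\qquad\text{if }|\nu|\le|\mu|.$$
Here $r^\mu=\epsilon^5$ for $V'$ and $r^\mu=\epsilon^6$ for $V''$. Hence every term on the right of \eqref{goursat} defines an operator of norm $O(\epsilon)$, except the term $\p_z\p_1V'$ in the second equation, which has norm $O(1)$. In the norm $\|F'\|+\epsilon^{1/2}\|F''\|$, the operator $\mathcal K$ therefore has norm $O(\epsilon^{1/2})$. For small $\epsilon$ the Neumann series gives the solution.
\end{proof}

\begin{lemma}\label{lemma-nonreal}
Fix $x$ and let $D(\zeta)=\det(\rho I-\Gamma(x,\zeta))$. If $c(x,p)>1$, then for some $\xi\in\R^3\setminus\{0\}$ the polynomial $\sigma\mapsto D(p+\sigma\xi)$ has a non-real root.
\end{lemma}

\begin{proof}
We have $D(rp)=\prod_{i=1}^3(\rho-r^2\lambda_i)$, where $\lambda_i>0$ are the eigenvalues of $\Gamma(x,p)$. Let $j\ge1$ of them be larger than $\rho$, and let $m\ge0$ of them be equal to $\rho$. Then $D(p+\sigma p)$ has $3+j$ negative roots, $3-j-m$ positive roots, and a root of order $m$ at $0$. A determinant vanishes at least to the order of the corank of the matrix. Hence
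$$D(p+\sigma\xi)=\sum_{l=m}^6\sigma^lD_l(\xi),$$
where $D_l$ is a real form of degree $l$, $D_m(p)\ne0$, and $D_6=-\det\Gamma(x,\cdot)$ is negative on $\R^3\setminus\{0\}$.

Take $q\in\R^3$ not parallel to $p$, and put
$$\xi_\theta=p\cos\theta+q\sin\theta,\qquad F(\theta,y)=(iy)^{-m}D(p+iy\xi_\theta).$$
If the lemma is false, then $F$ has no zero in $[0,\pi]\times(0,\infty)$. We follow its argument around a large rectangle in this strip. As $y$ increases from $0$ to $\infty$, the root count shows that $\arg F(0,y)$ increases by $\frac\pi2(2j+m)$. Since $F(\pi,y)=(-1)^m\overline{F(0,y)}$, the argument of $F(\pi,y)$ decreases by the same amount. The variation of $\arg F(\theta,y)$ in $\theta$ tends to zero as $y\to\infty$, because $D_6<0$. Therefore, as $y\to0$, the argument of $F(\cdot,y)$ changes by $\pi(2j+m)+o(1)$ over $[0,\pi]$. The values at the endpoints tend to the nonzero real numbers $D_m(\pm p)$. So for small $y$, the function $\Re F(\cdot,y)$ has at least $2j+m$ zeros in $(0,\pi)$.

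On the other hand,
$$\Re F(\theta,y)=D_m(\xi_\theta)-y^2D_{m+2}(\xi_\theta)+\cdots$$
extends to an entire function of $\theta$, which converges locally uniformly to $D_m(\xi_\theta)$ as $y\to0$. The limit is a nonzero form of degree $m$ in $(\cos\theta,\sin\theta)$ that does not vanish at $0$ or $\pi$. It has at most $m$ zeros in $[0,\pi]$, counted with multiplicity. By Hurwitz's theorem, $\Re F(\cdot,y)$ has at most $m$ zeros there for small $y$. This contradicts $j\ge1$.
\end{proof}

\end{document}
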